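\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\Sc}{sc}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Coincidence without the Pisot hypothesis]{Central sets and coincidence without the Pisot hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Barge and Zamboni showed that the strong coincidence conjecture for irreducible Pisot substitutions is equivalent to a statement about central sets, and asked when that statement holds for other substitutions. We prove it for every irreducible primitive substitution, on any alphabet and with any dilation: any two fixed points are proximal, each is carried to the other by a minimal idempotent of $\beta\N$, and every prefix of one occurs in the other along a central set. This is so even though strong coincidence itself can fail when the dilation is not a Pisot number. The proof rests on an alternative for pairs of overlapping tiles: under inflation they produce either a common tile or a dense set of relative positions. As a second application, the subshift of an irreducible non-Pisot substitution has no automorphisms other than the powers of the shift, and all its factor maps onto infinite subshifts are proximal.
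\end{abstract}

\maketitle

\section{Introduction}

Two fixed points $x$ and $y$ of a substitution are {\it strongly coincident} if they have prefixes $sc$ and $s'c$, where $c$ is a letter and the word $s'$ is a rearrangement of $s$. The condition goes back to Dekking \cite{De} and to Arnoux and Ito \cite{AI}. The {\it strong coincidence conjecture} predicts that it always holds for a primitive substitution that satisfies two hypotheses. The substitution should be {\it irreducible}, meaning that the characteristic polynomial of its matrix is irreducible over $\Q$. Its {\it dilation}, the Perron--Frobenius eigenvalue of that matrix, should be a Pisot number.

The conjecture is the combinatorial companion of the Pisot substitution conjecture, which predicts pure discrete spectrum under the same hypotheses \cite{ABBLS}. Barge and Diamond \cite{BD} proved strong coincidence on two letters. Proofs of the Pisot conjecture in general have recently been put forward; see \cite{N} and the announcements listed in \cite[Remark 1.1]{BMNST}. Our subject is what remains true when the Pisot hypothesis is removed.

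Strong coincidence does not remain true. The substitution
\begin{equation}\label{example}
a\mapsto aaaab,\qquad b\mapsto bbba
\end{equation}
is irreducible and primitive, but no non-empty prefix of one of its two fixed points is a rearrangement of a prefix of the other (Remark~\ref{rem:example}). There is, however, another form of the conjecture. Let $T$ be the shift. Two infinite words are {\it proximal} if they have arbitrarily long common blocks at equal positions. The {\it central sets} of Furstenberg \cite{F} are, by a theorem of Bergelson and Hindman \cite{BH}, the subsets of $\N$ that belong to a minimal idempotent ultrafilter of the Stone--\v Cech compactification $\beta\N$. Barge and Zamboni \cite{BZ} proved that, for irreducible Pisot substitutions, strong coincidence is equivalent to each of the three statements in Theorem~\ref{main} below. They asked under what conditions idempotent ultrafilters permute the fixed points of a general substitution \cite[Remark 4.2]{BZ}. We show that irreducibility alone is enough.

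\begin{thm}\label{main}
Let $\tau$ be an irreducible primitive substitution, and let $x$ and $y$ be fixed points of $\tau$ or of a power of $\tau$. Then:
\begin{enumerate}
\item $x$ and $y$ are proximal;
\item $y=p\text{-}\lim_n T^n(x)$ for some minimal idempotent $p\in\beta\N$;
\item the occurrences in $x$ of any given prefix of $y$ form a central set.
\end{enumerate}
\end{thm}

The matrix need not be unimodular, and the dilation may have conjugates outside or on the unit circle; in particular it may be a Salem number. Irreducibility cannot be dropped (Remark~\ref{rem:example}). Outside the Pisot case, statement (3) was known for weakly mixing subshifts, where the points proximal to a given point are dense \cite{F,AK,BPZ}. That argument gives no information about a specified pair, and indeed an example of Bergelson and Son recorded in \cite{BZ} satisfies (3) but neither (1) nor (2).

Theorem~\ref{main} comes from a result on the self-similar tilings of the line defined by $\tau$. An {\it overlap} is a pair of intersecting tiles, considered up to translation, and its {\it offset} is the displacement between them. Its {\it descendants} are the pairs obtained by inflating both tiles equally often and selecting a tile from each of the two resulting patches. It is {\it tame} if only finitely many of its descendants are overlaps. A {\it coincidence} is a pair of equal tiles. Formal definitions are in Section~\ref{sec:words}.

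\begin{thm}\label{alternative}
Let $\tau$ be an irreducible primitive substitution on at least two letters and let $o$ be an overlap. If the dilation is a Pisot number, assume that the offset of $o$ is an integer combination of tile lengths. Then exactly one of the following holds:
\begin{enumerate}
\item $o$ is tame, and one of its descendants is a coincidence;
\item for all letters $c,c'$, the offsets of the descendants of $o$ of type $(c,c')$ are dense in $\R$.
\end{enumerate}
\end{thm}

\begin{cor}\label{bounded}
Let $x$ and $y$ be fixed points of an irreducible primitive substitution. If the numbers of occurrences of each letter in $x_0\cdots x_n$ and in $y_0\cdots y_n$ differ by a bounded amount, then $x$ and $y$ are strongly coincident.
\end{cor}

For a Pisot dilation only alternative (1) occurs. Thus the proof includes one of the strong coincidence conjecture, and of the overlap coincidence condition that characterizes pure discrete spectrum \cite{So,ABBLS}. We claim no priority for that case, and we use none of the announced proofs. Without the Pisot hypothesis, the closest precedents for alternative (1) are the theorem of Barge and Kwapisz \cite{BK2} on almost everywhere embeddings of pseudo-Anosov maps in toral automorphisms, and a related conjecture of Barge and Gambaudo \cite{BG} for tiling spaces. Both assume unimodularity and hyperbolicity. On two letters, density phenomena like those in (2) were studied by Kenyon, Sadun and Solomyak \cite{KSS}.

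Theorem~\ref{alternative} also restricts the maps out of the subshift. The automorphism group of a primitive substitution subshift is a finite extension of the group generated by the shift \cite{CK,DDMP}, and every finite group occurs as the quotient \cite{DDMP}. In the irreducible non-Pisot case the quotient is trivial.

\begin{thm}\label{factors}
Let $X$ be the two-sided subshift of an irreducible primitive substitution whose dilation is not a Pisot number. Let $\pi,\pi':X\to Y$ be factor maps onto an infinite subshift. Then $\pi'=T^k\circ\pi$ for some $k\in\Z$, and any two points with the same image under $\pi$ are proximal. In particular, every automorphism of $X$ is a power of $T$.
\end{thm}

In Section~\ref{sec:spread} we measure the growth of the set of descendants of an overlap by means of Galois conjugates. Section~\ref{sec:tame} treats tame overlaps by linear algebra over a group ring. Section~\ref{sec:dense} treats the others by constructing sums of many offsets of comparable size. Density yields long common blocks of $x$ and $y$ at positions that are only approximately equal. In Section~\ref{sec:central} a recurrence argument in Hilbert space makes the positions exactly equal.

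\section{Words, substitutions and tilings}\label{sec:words}

Let $\tau$ be an irreducible primitive substitution on $\A=\{1,\dots,d\}$. We assume $d\ge2$, since on one letter there is only one infinite word. Write $|w|$ for the length of a word $w$ and $|w|_a$ for the number of occurrences of $a$ in it. Let $M=(|\tau(b)|_a)_{a,b}$ and let $\lambda$ be the dilation. Every power $\tau^q$ is again irreducible: the characteristic polynomial of $M^q$ is a power of the minimal polynomial of $\lambda^q$, and $\lambda^q$ is a simple root of it.

Choose a positive left eigenvector $(\ell_a)$ of $M$ with entries in $\Z[\lambda]$, and a positive right eigenvector $(\omega_a)$ with $\sum\ell_a\omega_a=1$. The entries of each vector are linearly independent over $\Q$, because a rational relation would also be satisfied by the $d$ Galois conjugate eigenvectors. Put
\[
L=\bigoplus_a\Z\ell_a,\qquad \ell(w)=\sum_a|w|_a\ell_a,\qquad \ell_{\min}=\min_a\ell_a .
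\]
Then $L$ is dense in $\R$, $\lambda L\subset L$ and $\ell(\tau(w))=\lambda\ell(w)$. Moreover, $\ell(s)=\ell(s')$ if and only if $s'$ is a rearrangement of $s$. For some $\gamma>0$ we have $|\tau^n(a)|=(\gamma\ell_a+o(1))\lambda^n$.

A word is {\it legal} if it occurs in some $\tau^n(a)$. Let $X\subset\A^\Z$ be the set of bi-infinite words all of whose factors are legal. The subshift $(X,T)$ is minimal and uniquely ergodic \cite{Q}. We need two more standard facts, for which see \cite{DHS} and \cite{Ad} respectively.
\begin{itemize}
\item[(F1)] There is $C_*$ such that every legal word of length at least $C_*n$ contains all legal words of length $n$.
\item[(F2)] There is $\beta\in(0,1)$ such that $|w|_a=\ell(w)\omega_a+O(|w|^\beta)$ for all legal words $w$.
\end{itemize}

A {\it tile} is a pair $e=(a,\alpha)\in\A\times\R$. It has {\it type} $a$, {\it endpoint} $\alpha$ and {\it support} $[\alpha,\alpha+\ell_a)$. If $\tau(a)=a_1\cdots a_k$, the {\it inflation} $\Phi e$ is the patch formed by the tiles $(a_i,\lambda\alpha+\ell(a_1\cdots a_{i-1}))$. By a {\it tiling} we always mean a set of tiles whose supports partition $\R$ and whose types spell a word of $X$. The map $\Phi$ takes tilings to tilings. If $S$ is a tile or a tiling and $\xi$ is a point of its support, we write
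\[
S_n(\xi)=\text{the tile of $\Phi^nS$ whose support contains $\lambda^n\xi$}.
\]

The {\it pair} $o=(a,b,t)$ is the translation class of $((a,\alpha),(b,\alpha+t))$. It has {\it type} $(a,b)$ and {\it offset} $t$, and we put $o+s=(a,b,t+s)$. If $(e,e')$ represents $o$, the {\it descendants of order $n\ge0$} of $o$ are the classes of all $(f,f')$ with $f\in\Phi^ne$ and $f'\in\Phi^ne'$. We do not require that $f$ and $f'$ intersect. Their offsets lie in $\lambda^nt+L$, and
\begin{equation}\label{shear}
\begin{gathered}
\text{if $o'$ is a descendant of order $n$ of $o$,}\\
\text{then $o'+\lambda^ns$ is a descendant of order $n$ of $o+s$.}
\end{gathered}
\end{equation}
Following \cite{So}, a pair is an {\it overlap} if the two supports meet, and a {\it coincidence} if it has the form $(c,c,0)$. An overlap is {\it tame} if only finitely many overlaps are descendants of it. It is {\it fat} if the supports meet in an interval of length at least $\ell_{\min}/2$. Given a tile and a tiling, the tile has a fat overlap with some tile of the tiling.

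The letter $C$ denotes constants that may change from line to line.

\section{The spread of an overlap}\label{sec:spread}

Let $\varphi$ range over the $d-1$ embeddings $\Q(\lambda)\to\mathbb C$ other than the inclusion, and write $\mu=\varphi(\lambda)$. For $v\in L$ put $\|v\|=\max_\varphi|\varphi(v)|$. A subset of $L$ on which both $|\cdot|$ and $\|\cdot\|$ are bounded is finite. Since $L$ consists of algebraic integers,
\begin{equation}\label{liouville}
|v|\ge\|v\|^{1-d}\qquad(v\in L\setminus\{0\}).
\end{equation}

Let $S,S'$ be two intersecting tiles, or two tilings, and let $J$ be the intersection of their supports. For $\xi\in J$ let $t_n(\xi)$ be the offset of $(S_n(\xi),S'_n(\xi))$. The {\it spread} is
\[
D_n(S,S')=\sup_{\xi,\xi'\in J}\|t_n(\xi)-t_n(\xi')\| .
\]
This defines in particular $D_n(o)$ for an overlap $o$. If an overlap $o'$ is a descendant of order $m$ of $o$, then $D_n(o')\le D_{m+n}(o)$.

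Fix $\varphi$ and the endpoint $\alpha_0$ of a tile of $S$. Put $f_n(\xi)=\varphi(\alpha-\lambda^n\alpha_0)$, where $\alpha$ is the endpoint of $S_n(\xi)$. Then
\begin{equation}\label{recursion}
f_{n+1}=\mu f_n+h_n ,
\end{equation}
where $h_n(\xi)$ is a fixed step function of the type of $S_n(\xi)$ and of the position of $\lambda^n\xi$ in that tile. Define $\alpha_0',f'_n,h'_n$ in the same way for $S'$, so that
\begin{equation}\label{offset}
\varphi\bigl(t_n(\xi)-\lambda^n(\alpha_0'-\alpha_0)\bigr)=f'_n(\xi)-f_n(\xi).
\end{equation}
If $|\mu|<1$ and $S$ is a tile, then \eqref{recursion} bounds $f_n$ uniformly. Hence $\varphi(\ell(w))$ is bounded on legal words $w$ when $|\mu|<1$. We also obtain the following well-known fact.

\begin{lemma}\label{pisot}
Let $\lambda$ be a Pisot number. Every overlap with offset in $L$ is tame, and the overlaps among its descendants of sufficiently large order lie in a finite set that depends only on $\tau$.
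\end{lemma}

\begin{proof}
By \eqref{recursion} and \eqref{offset}, $\|t_n(\xi)\|\le\|\lambda^nt_0\|+C$, and $\|\lambda^nt_0\|\to0$.
\end{proof}

{\it In the rest of this section $\lambda$ is not a Pisot number.} We first show that the spread is almost increasing. Averaging is needed here because $\mu$ may lie on the unit circle.

\begin{lemma}\label{monotone}
There is $C$ such that $D_m(S,S')\le D_n(S,S')+C$ whenever $m\le n$.
\end{lemma}

\begin{proof}
We compare the oscillations on $J$ of the functions $g_n=f'_n-f_n$. The oscillation of $g_m$ is bounded if $|\mu|<1$ or if $J$ is shorter than $\lambda^{-m}$. Otherwise let $I\subset J$ be an interval of length $\lambda^{-m}$. By (F2), for $i\ge m$ the means of $h_i$ and of $h'_i$ over $I$ are both within $C\lambda^{(\beta-1)(i-m)}$ of one and the same constant. Now
\[
g_m=\mu^{m-n}g_n-\sum_{i=m}^{n-1}\mu^{m-i-1}(h'_i-h_i),
\]
and $|\mu|\ge1$. So the means of $g_m$ and $\mu^{m-n}g_n$ over $I$ differ by at most $C$. Since $g_m$ varies by at most $C$ on $I$, the lemma follows.
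\end{proof}

For $t\in\R$ and a tiling $S$ let $G(t)=D_0(S,S+t)$. Only finitely many overlaps occur between $S$ and $S+t$, and by minimality they do not depend on $S$. Thus $G$ is finite and independent of $S$, and $D_n(S,S+t)=G(\lambda^nt)$. The function $G$ is even and subadditive. It is lower semicontinuous, since a small change of $t$ destroys no overlap and changes no difference of offsets.

\begin{lemma}\label{translate}
Let $S$ be a tiling and $v\in L\setminus\{0\}$.
\begin{enumerate}
\item $G(\lambda^nv)\to\infty$.
\item There is a bounded interval $I$ such that the Lebesgue measure of
$\{\xi\in I:S_n(\xi)\ne(S+v)_n(\xi)\}$ is not $O(\theta^n)$ for any $\theta<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $S'=S+v$, formula \eqref{offset} reads
\[
\varphi(t_n(\xi))=\mu^n\varphi(v)+f_n(\xi-v)-f_n(\xi).
\]
Eigenvectors for distinct eigenvalues give $\sum\varphi(\ell_a)\omega_a=0$, so $f_n(\xi)=o(|\xi|)$ by (F2). Therefore
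\begin{equation}\label{mean}
\text{the mean of $\varphi(t_n)$ over $\R$ is $\mu^n\varphi(v)$.}
\end{equation}

(1) By Lemma~\ref{monotone} it suffices to show that $G(\lambda^nv)$ is unbounded. Suppose that it is bounded. By \eqref{mean}, $|f_n(\xi-v)-f_n(\xi)|\le C$ for all $n$, $\xi$ and $\varphi$.

Assume first that $|\mu|>1$ for some $\varphi$. By \eqref{recursion}, $\mu^{-n}f_n$ converges to a function at bounded distance from $f_0$, and this limit has period $v$. So $f_0$ is bounded. This is impossible, as the numbers $\varphi(\ell(\tau^k(a)))=\mu^k\varphi(\ell_a)$ are increments of $f_0$.

Otherwise $|\mu|\le1$ for all $\varphi$, with equality for at least one. Then $\|t_n(\xi)\|$ is bounded, so the overlaps between $\Phi^nS$ and $\Phi^nS'$, for all $n$ together, form a finite set. Let $\delta_n$ be the row vector of the densities of the subsets of $\R$ that they cover; these exist by unique ergodicity. We have $\delta_{n+1}=\delta_n\Pi$ for a fixed stochastic matrix $\Pi$. For a suitable $q\ge1$ the powers $\Pi^{qn}$ converge, and then $\mu^{qn}$ converges by \eqref{mean}. If $|\mu|=1$ this forces $\mu^q=1$, and hence $\lambda^q=1$, which is absurd.

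(2) Let $I$ contain a copy of every overlap between $S$ and $S'$, and choose $\varphi$ with $|\mu|\ge1$. If the measure were $O(\theta^n)$, then $t_n$ would vanish outside a set of density $O(\theta^n)$. By \eqref{recursion}, $|\varphi(t_n)|\le C(n+1)|\mu|^n$. So \eqref{mean} would give $|\varphi(v)|\le C(n+1)\theta^n$ for all $n$, whereas $\varphi(v)\ne0$.
\end{proof}

\begin{lemma}\label{triangle}
There are $\eta\in(0,\ell_{\min}/4)$ and $n_0$ such that, for every fat overlap $o$, every $|s|\le\eta$ and every $n\ge n_0$,
\[
G(\lambda^ns)\le D_n(o)+D_n(o+s).
\]
\end{lemma}

\begin{proof}
Let $(e,e')$ represent $o$. The supports of $e$, $e'$ and $e'+s$ have in common an interval $I$ of length $\ell_{\min}/4$. The overlap of $S$ and $S+t$ at a point depends only on the part of $S$ within distance $|t|$ of that point. So by (F1), if $\eta$ is small and $n$ is large, every overlap between a tiling and its translate by $\lambda^ns$ occurs between $\Phi^ne'$ and $\Phi^n(e'+s)$ at a point of $\lambda^nI$. At that point its offset is the difference of the offsets of a descendant of $o+s$ and a descendant of $o$.
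\end{proof}

\begin{proposition}\label{active}
There are only finitely many tame fat overlaps. Moreover there is a set of fat overlaps, called \emph{active}, with the following properties.
\begin{enumerate}
\item Every overlap that is not tame has an active descendant.
\item For each $N$ there is $m_N$ such that, for every $m\ge m_N$, every active overlap has $N$ active descendants of order $m$ whose offsets are distinct and at mutual $\|\cdot\|$-distance at most $CN$. Here $C$ depends only on $\tau$.
\end{enumerate}
\end{proposition}

\begin{proof}
The overlaps between $\Phi^ne$ and $\Phi^ne'$ are ordered from left to right. By a {\it run} we mean a sequence of consecutive ones, and by its diameter the $\|\cdot\|$-diameter of its offsets. Neighbouring offsets in a run differ by an element of a fixed finite subset of $L$, of norm at most $C_0$ say. Fat overlaps occur in a run with bounded gaps.

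Consider a run of diameter at least $K$. Starting from a suitable member, walk along it until the offset has first moved by at least $K$ in the norm $\|\cdot\|$. The fat overlaps met on the way have at least $K/C-C$ distinct offsets, all in a fixed bounded real interval. We fix $K$ so large that, by the pigeonhole principle, two of them have the form $o'$ and $o'+v$ with $v$ in the finite set
\[
F=\{v\in L:\ 0<|v|\le\eta,\ \|v\|\le 2K+2C_0\}.
\]
Put $g(n)=\frac12\min_{v\in F}G(\lambda^nv)$, which tends to infinity by Lemma~\ref{translate}. By Lemma~\ref{triangle}, for each $n\ge n_0$ the run contains a fat overlap with $D_n\ge g(n)$.

Fix $n_1\ge n_0$ with $g(n_1)\ge K$, and call $o$ {\it active} if it is fat and $D_{n_1}(o)\ge K$. We have shown that every run of diameter at least $K$ contains an active overlap, and that
\begin{equation}\label{growth}
D_{n_1+n}(o)\ge g(n)\qquad(o\text{ active},\ n\ge n_0).
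\end{equation}

We prove (2). Put $K'=K+2C_0$. By \eqref{growth} there is $m_N$ such that $D_m(o)\ge NK'$ for all active $o$ and all $m\ge m_N$. Walk along the run of order $m$ between two offsets at distance at least $NK'$. For each $0\le i<N$ there is a subrun of diameter at least $K$ on which the distance from the initial offset stays in $[iK',(i+1)K')$. Take one active overlap from each of these subruns.

For the remaining statements, call an overlap {\it calm} if $D_n<K$ for all $n$. An overlap that is not calm has an active descendant, so its spread is unbounded by \eqref{growth}. In particular tame overlaps are calm. It suffices to show that there are finitely many calm fat overlaps and that calm overlaps are tame.

The set $H=\{t\in\R:\sup_nG(\lambda^nt)<\infty\}$ is a group with $\lambda H\subset H$. Suppose that $H\ne\{0\}$. Then $H$ is dense, because $\lambda$ is irrational. For $t\in H$ with $|t|\le\eta$, the overlap $(a,a,t)$ has $D_n\le G(\lambda^nt)$ and is therefore calm. Lemma~\ref{triangle}, applied to $o=(a,a,0)$, gives $G(\lambda^nt)\le K$ for $n\ge n_0$. By lower semicontinuity this bound holds for all $|t|\le\eta$, contrary to Lemma~\ref{translate}(1). Hence $H=\{0\}$.

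By Lemma~\ref{triangle}, the offsets of two distinct calm fat overlaps of the same type are thus more than $\eta$ apart. So there are finitely many calm fat overlaps. Finally, if $o$ is calm, then the overlaps descending from it are calm, and each one of large order is within a bounded number of steps of a fat one. Hence $o$ is tame.
\end{proof}

\section{Tame overlaps}\label{sec:tame}

In this section $\lambda$ is arbitrary. Put $\Lambda=L$ if $\lambda$ is a Pisot number and $\Lambda=\R$ otherwise. All tiles in this section have their endpoints in $\Lambda$.

\begin{proposition}\label{tame}
Every tame overlap with offset in $\Lambda$ has a coincidence among its descendants.
\end{proposition}

We use maximal families of non-coincident tilings, as in the theory of the coincidence rank \cite{BD,BK1}. The pairs of words $(ab,ba)$ that appear below also figure in the criterion for pure discrete spectrum of \cite{BSW}.

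\subsection{Stacks and chains}
A {\it stack} of size $k$ is a tuple of tilings $(S^1,\dots,S^k)$ such that the overlaps between $\Phi^nS^i$ and $\Phi^nS^j$, for all $i\ne j$ and $n\ge0$, form a finite set that contains no coincidence.

The size of a stack is bounded. Indeed, for large $n$ its fat overlaps lie in a finite set depending only on $\tau$, by Lemma~\ref{pisot} or Proposition~\ref{active}. A given tile of $\Phi^nS^1$ has a fat overlap with each $\Phi^nS^j$, and these overlaps are distinct for distinct $j$. Let $r\ge1$ be the maximal size, and fix a stack $\Gamma=(S^1,\dots,S^r)$.

\begin{lemma}\label{limit}
Let the supports of the tiles $e^1,\dots,e^{r+1}$ have non-empty intersection $J$. Suppose that the tuples $(e^1_n(\xi),\dots,e^{r+1}_n(\xi))$, for $n\ge0$ and $\xi\in J$, fall into finitely many translation classes. Then one of these tuples has two equal entries.
\end{lemma}

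\begin{proof}
Translate the patches $\Phi^ne^i$ together, so that an endpoint of $\Phi^ne^1$ nearest to the middle of $\lambda^nJ$ is at $0$. On each bounded interval there are only finitely many possibilities for the translated patches. A diagonal subsequence therefore yields $r+1$ tilings. If no tuple had two equal entries, they would form a stack.
\end{proof}

By this lemma, Proposition~\ref{tame} follows once we show that $r=1$.

A {\it chain} $c$ assigns to each $\xi\in\R$ a finite formal $\Q$-linear combination $c(\xi)$ of tiles whose supports contain $\xi$, and is a step function on every bounded interval. A tile $e$ is the chain equal to $e$ on its support and to $0$ elsewhere. A tiling is the sum of its tiles, and we also write $\Gamma$ for the chain $S^1+\dots+S^r$. The chain $c|_I$ equals $c$ on the interval $I$ and $0$ elsewhere. We define $c_n(\xi)$ by replacing each tile $e$ in $c(\xi)$ with $e_n(\xi)$.

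Chains form a module over the group ring $R=\Q[\Lambda]$, in which $z^v$ denotes translation by $v$. Write $c\equiv c'$ if, for every bounded interval $I$, there is $\theta<1$ such that
\[
\operatorname{Leb}\{\xi\in I:c_n(\xi)\ne c'_n(\xi)\}=O(\theta^n).
\]
This equivalence relation respects the module operations and restriction to intervals.

\begin{lemma}\label{unique}
If a tile $e$ belongs to a tiling of $\Gamma$ and to a tiling of $\Gamma+v$, where $v\in\Lambda$, then $\Gamma\equiv\Gamma+v$ on the support of $e$.
\end{lemma}

\begin{proof}
Fix a tiling $S'$ of $\Gamma+v$. Consider the tuples $(S^1_n(\xi),\dots,S^r_n(\xi),S'_n(\xi))$ with $n\ge0$ and $\xi$ in the support of $e$. Each entry has one of finitely many offsets from $e_n(\xi)$, so these tuples fall into finitely many translation classes. The first $r$ entries are always distinct. By Lemma~\ref{limit}, each class gives rise, within a bounded number of inflations and on a definite proportion of its common support, to a tuple whose last entry equals one of the others. Such an equality persists under further inflation. Hence $S'_n(\xi)$ is one of the $S^i_n(\xi)$, except on a set of exponentially small measure. The $r$ choices of $S'$ give $r$ distinct tiles, which must then be all of the $S^i_n(\xi)$.
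\end{proof}

For each letter $a$ choose a translate $\Gamma^a$ of $\Gamma$ whose first tiling contains $(a,0)$. For $e=(a,\alpha)$ put $\Gamma^e=\Gamma^a+\alpha$. Define an operator $Q$ on chains by
\[
(Qc)(\xi)=\sum_eq_e\bigl(\Gamma^e(\xi)-re\bigr)\qquad\text{when}\quad c(\xi)=\sum_eq_ee .
\]
It is $R$-linear and commutes with restriction. Lemma~\ref{unique} gives
\begin{equation}\label{Q}
QS^i\equiv\Gamma-rS^i,\qquad\text{and so}\qquad Q\Gamma\equiv0 .
\end{equation}

\subsection{Cycles}
Let $\mathcal C$ be the $R$-module of finite linear combinations of whole tiles. Define $\partial:\mathcal C\to R$ by $\partial(a,\alpha)=z^{\alpha+\ell_a}-z^\alpha$. For a word $w$ let $\langle w\rangle\in\mathcal C$ be the sum of the consecutive tiles that spell $w$ starting at $0$. Since the $\ell_a$ are rationally independent, the graph with vertex set $\Lambda$ whose edges are the tiles is a disjoint union of copies of the standard grid $\Z^d$. Hence $\ker\partial$ is generated over $R$ by the squares
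\[
\sigma_{ab}=\langle ab\rangle-\langle ba\rangle\qquad(a<b).
\]
Write $q(1)$ for the sum of the coefficients of $q\in R$. Moving the letters of a word $w'$ past those of a word $w$, one transposition at a time, we obtain
\begin{equation}\label{commutator}
\langle ww'\rangle-\langle w'w\rangle=\sum_{a<b}q_{ab}\sigma_{ab},\qquad q_{ab}(1)=|w|_a|w'|_b-|w|_b|w'|_a .
\end{equation}

\begin{lemma}\label{cycles}
$Qc\equiv0$ for every $c\in\ker\partial$.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the submodule $\{c\in\mathcal C:Qc\equiv0\}$. We first observe that
\begin{equation}\label{saturated}
0\ne\Delta\in R,\quad c\in\mathcal C,\quad\Delta c\in\mathcal K\quad\Longrightarrow\quad c\in\mathcal K .
\end{equation}
After multiplication by a unit, $\Delta=1-q$, where $q$ involves only positive exponents. Then $c-q^kc\in\mathcal K$ for every $k$. For large $k$ the support of $q^kc$ lies to the right of that of $c$, and restriction gives $Qc\equiv0$.

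The tuples $(S^1(\xi),\dots,S^r(\xi))$ fall into finitely many translation classes. So there are a point $\xi_0$ and arbitrarily large $v>0$ with $S^i(\xi_0+v)=S^i(\xi_0)+v$ for all $i$. Let $\alpha_i$ be the endpoint of $S^i(\xi_0)$, and let $w^i_v$ be the word spelled by $S^i$ on $[\alpha_i,\alpha_i+v)$. As $\ell(w^i_v)=v$, the vector $[v]=(|w^i_v|_a)_a$ does not depend on $i$. By (F2), $[v]/v$ tends to $(\omega_a)$, which lies in no rational hyperplane. We can thus choose $v_1,\dots,v_d$ such that $[v_1],\dots,[v_d]$ are linearly independent.

Put $c_k=\sum_iz^{\alpha_i}\langle w^i_{v_k}\rangle$, and for $k<l$ put
\[
\zeta_{kl}=(1-z^{v_l})c_k-(1-z^{v_k})c_l
=\sum_iz^{\alpha_i}\bigl(\langle w^i_{v_k}w^i_{v_l}\rangle-\langle w^i_{v_l}w^i_{v_k}\rangle\bigr).
\]
With $c_0=\sum_iS^i|_{[\alpha_i,\xi_0)}$ we have
\[
c_k=\Gamma|_{[\xi_0,\xi_0+v_k)}+(1-z^{v_k})c_0 .
\]
The terms containing $c_0$ cancel in $\zeta_{kl}$. What remains is an $R$-linear combination of restrictions of $\Gamma$, so $\zeta_{kl}\in\mathcal K$ by \eqref{Q}.

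By \eqref{commutator}, the $\zeta_{kl}$ are obtained from the $\sigma_{ab}$ by a square matrix over $R$ of size $\binom d2$. Its value at $1$ is $r$ times the second exterior power of the matrix with rows $[v_1],\dots,[v_d]$, and so is non-singular. Its determinant $\Delta$ is therefore non-zero. By Cramer's rule $\Delta\sigma_{ab}\in\mathcal K$, and by \eqref{saturated} $\sigma_{ab}\in\mathcal K$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{tame}]
Suppose that $r\ge2$, and write $S=S^1$. Given $v\in L$, choose $c\in\mathcal C$ with $\partial c=z^v-1$. For endpoints $\alpha<\alpha'$ of $S$, the chain
\[
(z^v-1)S|_{[\alpha,\alpha')}-(z^{\alpha'}-z^\alpha)c
\]
lies in $\ker\partial$. It agrees with $(z^v-1)S$ on any given bounded interval if $-\alpha$ and $\alpha'$ are large. By Lemma~\ref{cycles} and \eqref{Q},
\[
z^v(\Gamma-rS)\equiv\Gamma-rS .
\]
The $r$ tiles in $(\Gamma-rS)_n(\xi)$ are distinct, and $S_n(\xi)$ is the only one with a negative coefficient. It follows that
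\[
S+v\equiv S\qquad\text{for all }v\in L .
\]
If $\lambda$ is not a Pisot number, this contradicts Lemma~\ref{translate}(2). If it is, then any tile of $S^2$ belongs to $S+v$ for some $v\in L$. Then $\Phi^nS^1$ and $\Phi^nS^2$ share a tile for large $n$, contrary to the definition of a stack. Thus $r=1$.
\end{proof}

\section{Dense overlaps}\label{sec:dense}

The next proposition completes the proof of Theorem~\ref{alternative}, in view of Lemma~\ref{pisot} and Proposition~\ref{tame}. (The two alternatives are clearly exclusive.)

\begin{proposition}\label{dense}
Suppose that $\lambda$ is not a Pisot number and that the overlap $o_0$ is not tame. Then for all letters $c,c'$ the offsets of the descendants of $o_0$ of type $(c,c')$ are dense in $\R$.
\end{proposition}

The idea, that a sum of many sets each of which is spread over many scales must fill up at some scale, is familiar from the theory of self-similar sets \cite{Ho}. An elementary version suffices here. For a finite set $E\subset\R$ define its set of {\it scales} by
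\[
\Sc(E)=\{j\in\Z:\ \lambda^{-j}\le|s|<\lambda^{1-j}\text{ for some }s\in E\}.
\]
Note that $\Sc(\lambda^mE)=\Sc(E)-m$.

\begin{lemma}\label{star}
There is $\kappa>0$ such that for each large $n$ there is $m(n)$ with the following property. If $o$ is active and $m\ge m(n)$, then there are an active overlap $o'$ and a finite set $E\ni0$ such that $o'+E$ consists of descendants of order $m$ of $o$, and $\#(\Sc(E)\cap[1,n])\ge\kappa n$.
\end{lemma}

\begin{proof}
Fix an integer $q>2\lambda$. We claim that every non-empty finite set $B\subset\R$ contains a point $t$ with $\#\Sc(B-t)\ge\log_q\#B$. If $\#B\ge2$, cut the convex hull of $B$ into $q$ equal intervals. One of them meets $B$ in a proper subset $B'$ with $\#B'\ge\#B/q$. Choose $t\in B'$ by induction. One of the extreme points of $B$ is at distance more than $\lambda\operatorname{diam}B'$ from $t$, and so contributes a scale not in $\Sc(B'-t)$. This proves the claim.

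Apply Proposition~\ref{active}(2) with $N=\lfloor\lambda^{n/d}\rfloor$. By \eqref{liouville} the $N$ offsets are at least $(CN)^{1-d}$ apart, and this exceeds $\lambda^{-n}$ for large $n$. At least $N/C$ of these active overlaps have the same type and have offsets in an interval of length less than $1$. Let $B$ be the set of their offsets. All scales of $B-B$ lie in $[1,n]$. Take $t$ from the claim, let $o'$ be the overlap with offset $t$, and put $E=B-t$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{dense}]
Let $\mathcal O$ be the set of all descendants of $o_0$. We show by induction on $k\ge0$ that there are arbitrarily large $n$ for which one can find an active $o$ and finite sets $E_1,\dots,E_k$, each containing $0$, with
\begin{equation}\label{sums}
o+E_1+\dots+E_k\subset\mathcal O,\qquad
\sum_{i=1}^k\#(\Sc(E_i)\cap[1,n])\ge\frac{k\kappa n}{2}.
\end{equation}
For $k=0$ this is Proposition~\ref{active}(1). Assume it for $k$, and fix a large $n$. Take $o,E_1,\dots,E_k$ satisfying \eqref{sums} with a much larger $n'$ in place of $n$. All but $m(n)+n$ of the integers in $[1,n']$ can be covered by at most $n'/n$ blocks $[m+1,m+n]$ with $m\ge m(n)$. So one of these blocks satisfies
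\[
\sum_{i=1}^k\#(\Sc(E_i)\cap[m+1,m+n])\ge\frac{k\kappa n}2-\frac{kn(m(n)+n)}{n'}\ge\frac{(k-1)\kappa n}2 .
\]
Apply Lemma~\ref{star} to $o$ and this $m$. By \eqref{shear},
\[
o'+E+\lambda^mE_1+\dots+\lambda^mE_k\subset\mathcal O .
\]
These $k+1$ summands have in total at least $\kappa n+(k-1)\kappa n/2=(k+1)\kappa n/2$ scales in $[1,n]$. This completes the induction.

Now fix $c,c'$, a real number $t$ and $\varepsilon>0$. Choose $\rho$ such that, in a tiling, every interval of length $\rho$ contains the endpoint of a tile of each type. There is $m_1$ such that for $m\ge m_1$ every fat overlap has descendants $(c,c',t^-)$ and $(c,c',t^+)$ of order $m$ with
\[
t-\rho\le t^-\le t\le t^+\le t+\rho .
\]
To find them, take a tile of type $c$ near the middle of the inflated intersection, and then suitably placed tiles of type $c'$ in the other patch.

Choose positive integers $j_0$, $h$ and $k$ with $\lambda^{1-j_0}<\varepsilon$, $h\ge\rho\lambda^{j_0}$ and $k\kappa\ge8h$. Apply \eqref{sums} with $n$ so large that the scales $j\le j_0+m_1$ contribute at most $k\kappa n/4$ to the sum. Then some $j>j_0+m_1$ lies in $\Sc(E_i)$ for at least $k\kappa/4\ge2h$ indices $i$. So there are numbers $s_1,\dots,s_h$ of scale $j$ and of the same sign, taken from different sets $E_i$.

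Suppose that they are positive; otherwise use $t^+$ in what follows. Put $m=j-j_0$. By \eqref{shear},
\[
\bigl(c,\,c',\,t^-+\lambda^m(s_1+\dots+s_i)\bigr)\in\mathcal O\qquad(0\le i\le h).
\]
These offsets increase in steps smaller than $\varepsilon$ from $t^-$ to at least $t^-+\rho$. One of them is within $\varepsilon$ of $t$.
\end{proof}

\section{Proximality and central sets}\label{sec:central}

Passing to a power of $\tau$, we assume that $x$ and $y$ are fixed by $\tau$. Let $a$ and $b$ be their first letters. We may assume $a\ne b$, since otherwise $x=y$. Put
\[
A_c=\{\ell(s):sc\text{ is a prefix of }x\},\qquad
B_c=\{\ell(s):sc\text{ is a prefix of }y\}.
\]
The offsets of the descendants of type $(c,c')$ of the overlap $(a,b,0)$ form the set $B_{c'}-A_c$. So Theorem~\ref{alternative} says that {\it either $x$ and $y$ are strongly coincident, or all the sets $B_{c'}-A_c$ are dense in $\R$.}

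Corollary~\ref{bounded} follows at once. Under its hypothesis each element of $B_{c'}-A_c$ has the form $v\pm\ell(w)$, where $v$ lies in a fixed finite set and $w$ is a word, and such numbers are not dense.

If $x$ and $y$ are strongly coincident, with prefixes $sc$ and $s'c$, then $\tau^n(c)$ occurs in both at position $|\tau^n(s)|=|\tau^n(s')|$. So they are proximal. In proving proximality we may therefore assume that the sets
\[
O=B_b-A_a\qquad\text{and}\qquad O'=B_a-A_a
\]
are dense, and we do so in the next two lemmas.

\subsection{A set of recurrence}
We have $0\in O$, $\lambda O\subset O$ and $\lambda O'\subset O'$. Also, for each $t\in O$ and each $t'\in O'$,
\begin{equation}\label{IP}
t+\lambda^mO\subset O\quad\text{and}\quad t'+\lambda^mO\subset O'\qquad\text{for all large }m .
\end{equation}
Indeed, given prefixes of $x$ and $y$ are prefixes of $\tau^m(a)$ and $\tau^m(b)$ for large $m$. These words occur in $x$ and $y$ at the points of $\lambda^mA_a$ and $\lambda^mB_b$ respectively.

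Write $kO$ for the $k$-fold sumset of $O$. The first part of the next proof is known for Pisot substitutions \cite{BK1}.

\begin{lemma}\label{returns}
There are $k$ and $m_0$ such that $\lambda^{m_0}O'\subset kO-kO$.
\end{lemma}

\begin{proof}
Let $L'$ be the group generated by $A_a$, and let $L''$ be the group of all $v\in L$ with $\lambda^mv\in L'$ for large $m$. We show that $L''=L$. If $\tau^m(c)$ contains $a$, then $\lambda^m(A_c-A_c)\subset A_a-A_a$. So $A_c$ lies in a single coset $h(c)\in L/L''$.

Form the graph with two vertices $c^-,c^+$ for each letter $c$, and with an edge joining $c^+$ to $c'^{\,-}$ whenever $cc'$ is legal. The labelling $c^-\mapsto h(c)$, $c^+\mapsto h(c)+\ell_c$ is constant on components. It is thus enough to prove that the graph is connected. Let $\chi$ be the indicator function of a component. The sum of $\chi(c^+)-\chi(c^-)$ over the letters of a legal word telescopes, so $\sum_c\omega_c(\chi(c^+)-\chi(c^-))=0$ by (F2). The $\omega_c$ are rationally independent, so $\chi(c^+)=\chi(c^-)$ for every $c$. Reading along $x$, we see that $\chi$ is constant.

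Hence $\lambda^{m_0}L\subset L'$ for some $m_0$. Since $-A_a\subset O$ and $0\in O$, each element of $L'$ lies in some $kO-kO$. Finally $b$ occurs in $y$ with bounded gaps, so $O'\subset O+F$ for a finite set $F\subset L$. The lemma follows.
\end{proof}

The proof of the following lemma begins with a version of the principle that limits of unitary operators along idempotents are projections; see \cite{Be}. By \eqref{IP}, that principle applies to $O$. Density and Lemma~\ref{returns} allow us to pass from $O$ to $O'$.

\begin{lemma}\label{recurrence}
Let $(U_t)_{t\in L}$ be a unitary representation of the discrete group $L$, and let $f$ be a vector whose projection on the invariant vectors is non-zero. For each $\varepsilon_0>0$ there is $t\in O'$ with $|t|<\varepsilon_0$ and $\operatorname{Re}\langle U_tf,f\rangle>0$.
\end{lemma}

\begin{proof}
Put $E_{n,\varepsilon}=\lambda^nO\cap(-\varepsilon,\varepsilon)$, and let $W_{n,\varepsilon}$ be the closed convex hull of $\{U_tf:t\in E_{n,\varepsilon}\}$. These sets contain $f$, and they decrease as $n\to\infty$ and $\varepsilon\to0$. Let $f_{n,\varepsilon}$ be the element of least norm in $W_{n,\varepsilon}$. In the Hilbert norm,
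\begin{equation}\label{convex}
\|g-f_{n,\varepsilon}\|^2\le\|g\|^2-\|f_{n,\varepsilon}\|^2\qquad(g\in W_{n,\varepsilon}).
\end{equation}
The norms $\|f_{n,\varepsilon}\|$ increase and are bounded. So $f_{n,\varepsilon}$ converges to a vector $f_*$, which lies in every $W_{n,\varepsilon}$. It has the same invariant part as $f$, so $f_*\ne0$. Taking $g=f$ in \eqref{convex} and passing to the limit gives
\begin{equation}\label{positive}
\operatorname{Re}\langle f_*,f\rangle\ge\|f_*\|^2>0 .
\end{equation}

The function $\Theta(t)=\|U_tf_*-f_*\|$ is even and subadditive. If $t\in E_{n,\varepsilon}$, then by \eqref{IP} there are $n',\varepsilon'$ with $t+E_{n',\varepsilon'}\subset E_{n,\varepsilon}$. Thus $U_tf_*\in U_tW_{n',\varepsilon'}\subset W_{n,\varepsilon}$. Now apply \eqref{convex} with $g=U_tf_*$. Given $\delta>0$, we find $n$ and $\varepsilon\le\varepsilon_0$ such that $\Theta\le\delta$ on $E_{n,\varepsilon}$.

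Next we show that
\begin{equation}\label{continuous}
t,t'\in\lambda^nO,\quad|t-t'|<\varepsilon\quad\Longrightarrow\quad\Theta(t-t')\le2\delta .
\end{equation}
For large $m$, both $t+\lambda^mO$ and $t'+\lambda^mO$ lie in $\lambda^nO$. By density there is $s\in\lambda^mO$ so close to $-t$ that $t+s$ and $t'+s$ belong to $E_{n,\varepsilon}$. This gives \eqref{continuous}.

Let $t_1,t_2\in\lambda^nO$. Choose $m\ge n$ with $t_1+\lambda^mO\subset\lambda^nO$, and choose $s\in\lambda^mO$ very close to $t_2$. Then $t=t_1+s$ belongs to $\lambda^nO$ and is as close to $t_1+t_2$ as we please. By \eqref{continuous}, $\Theta(t_1+t_2-t)\le2\delta$. By induction, arbitrarily close to any sum $t_1+\dots+t_k$ of elements of $\lambda^nO$ there is $t\in\lambda^nO$ with $\Theta(t_1+\dots+t_k-t)\le2(k-1)\delta$. Applying this to two such sums, and \eqref{continuous} once more, we get
\[
\Theta\le4k\delta\quad\text{on}\quad\lambda^n(kO-kO)\cap(-\varepsilon,\varepsilon).
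\]

Take $k$ and $m_0$ from Lemma~\ref{returns}; they do not depend on $\delta$. As $O'$ is dense, there is $t_0\in\lambda^{n+m_0}O'\subset O'$ with $|t_0|<\varepsilon$, and then $\Theta(t_0)\le4k\delta$. If $\delta$ is small enough, \eqref{positive} gives $\operatorname{Re}\langle U_{t_0}f_*,f\rangle>0$. By \eqref{IP} there are $n',\varepsilon'$ with $t_0+E_{n',\varepsilon'}\subset O'\cap(-\varepsilon_0,\varepsilon_0)$. Since $f_*\in W_{n',\varepsilon'}$, some $t\in E_{n',\varepsilon'}$ satisfies $\operatorname{Re}\langle U_{t_0+t}f,f\rangle>0$.
\end{proof}

\subsection{Fixed points}

\begin{proof}[Proof of Theorem~\ref{main}]
For (1) we may assume, as explained above, that $O$ and $O'$ are dense. Let $w$ be any legal word. We show that it occurs in $x$ and in $y$ at the same position.

Let $\nu$ be the invariant probability measure on $X$ and let $Z\subset X$ be the cylinder of $w$, so that $\nu(Z)>0$. Let $\psi_j:L\to\Z$ be the homomorphism with $\psi_j(\ell_c)=|\tau^j(c)|$ for every letter $c$. As $L$ is countable, the limit
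\[
P(t)=\lim_j\nu\bigl(Z\cap T^{-\psi_j(t)}Z\bigr)
\]
exists for all $t\in L$ along a subsequence of $j$. The function $P-\nu(Z)^2$ is a limit of positive definite functions on $L$, so it is positive definite. Hence $P(t)=\langle U_tf,f\rangle$ for some unitary representation $U$ and some vector $f$ with non-zero invariant part. By Lemma~\ref{recurrence} there is $t\in O'$ with $|t|<\ell_a/(2C_*)$ and $P(t)>0$.

Write $t=\ell(s')-\ell(s)$, where $sa$ is a prefix of $x$ and $s'a$ is a prefix of $y$. Put $k_j=\psi_j(t)$. The word $\tau^j(a)$ occurs in $x$ at position $|\tau^j(s)|$, and in $y$ at position $|\tau^j(s')|=|\tau^j(s)|+k_j$.

Since $P(t)>0$, for infinitely many $j$ there is a legal word of length $|w|+|k_j|$ that begins and ends with $w$. Since $k_j/|\tau^j(a)|\to t/\ell_a$, it follows from (F1) that this word occurs in $\tau^j(a)$ when $j$ is large. So $w$ occurs in $\tau^j(a)$ at two positions of the form $i$ and $i-k_j$. The first gives an occurrence in $x$ at $|\tau^j(s)|+i$. The second gives an occurrence in $y$ at $|\tau^j(s)|+k_j+(i-k_j)$, which is the same position. This proves (1).

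By \cite[Theorem 19.26]{HS}, if $x$ and $y$ are proximal and $y$ is uniformly recurrent, then $y=p\text{-}\lim_nT^n(x)$ for a minimal idempotent $p$. Fixed points of primitive substitutions are uniformly recurrent, so (2) follows. The set of occurrences in $x$ of any prefix of $y$ then belongs to $p$, which gives (3).
\end{proof}

\begin{remark}\label{rem:example}
The substitution \eqref{example} has characteristic polynomial $t^2-7t+11$, which is irreducible. Put $g=(1+\sqrt5)/2$, $\mu=4-g$ and $\chi(w)=|w|_a-g|w|_b$, so that $\chi(\tau(w))=\mu\chi(w)$. We claim that $\mu^{-n}\chi$ takes values in $(0,3]$ on the non-empty prefixes of $\tau^n(a)$, and in $[-3,0)$ on those of $\tau^n(b)$. This holds for $n=0$. If it holds for $n$, then $\mu^{-n}\chi$ takes values in $(0,6]$ on the non-empty prefixes of $\tau^{n+1}(a)$ and in $[-3-2g,0)$ on those of $\tau^{n+1}(b)$. Since $6<3+2g<3\mu$, the claim follows. Thus the two fixed points are not strongly coincident, although by Theorem~\ref{main} they are proximal.

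On the other hand, consider the primitive substitution
\[
a_i\mapsto a_ia_ia_ia_ib_{i+1},\qquad b_i\mapsto b_ib_ib_ia_i\qquad(i\in\Z/2\Z).
\]
It has the same dilation but is reducible. Its fixed points beginning with $a_0$ and $a_1$ differ at every position, and exchanging the indices is an automorphism of order two. So irreducibility is needed in Theorems~\ref{main} and~\ref{factors}. We do not characterize the reducible substitutions for which the conclusion of Theorem~\ref{main} holds.
\end{remark}

\subsection{Factor maps}

\begin{proof}[Proof of Theorem~\ref{factors}]
The maps $\pi$ and $\pi'$ are sliding block codes, of radius $\rho$ say. Let $x,y\in X$ now be any two points with $\pi(x)=\pi'(y)$. For each $n$, both are concatenations of blocks $\tau^n(c)$. Choose a block $\tau^n(a)$ of $x$ and a block $\tau^n(b)$ of $y$, at positive positions, that share at least $\frac12\min_c|\tau^n(c)|$ positions. Along a subsequence of $n$, the letters $a$ and $b$ are constant, and the displacement between the blocks divided by $\gamma\lambda^n$ converges to some $t$. Then $(a,b,t)$ is an overlap.

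In either case of Theorem~\ref{alternative}, this overlap has a descendant $(c,c,t')$ with $|t'|<\ell_c/(2C_*)$. Let $m$ be its order. For $n$ in the subsequence, the word $w=\tau^{n-m}(c)$ occurs in $x$ at some position $i>0$ and in $y$ at a position $i+k$, where $k/|w|\to t'/\ell_c$. By (F1), for large $n$ the word $w$ contains every legal word of length $|k|+2\rho+1$.

Whenever the windows of radius $\rho$ about $j$ and $j-k$ both lie in $[i,i+|w|)$, we have
\[
\pi(x)_j=\pi'(y)_j=\pi'(x)_{j-k}.
\]
The two outer terms depend only on a factor of $w$ of length $|k|+2\rho+1$, and every legal word of that length arises. Hence $\pi'=T^k\circ\pi$ on $X$.

If $\pi'=\pi$, then $T^k$ is the identity on the infinite subshift $Y$, so $k=0$. The arbitrarily long words $w$ then occur in $x$ and $y$ at equal positions, so $x$ and $y$ are proximal. The statement on automorphisms is the case $Y=X$, $\pi=\mathrm{id}$.
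\end{proof}

\end{document}
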